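# Hales–Jewett numbers grow at least doubly exponentially

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathrm{HJ}(k,2)\ge 2^{2^{ck}}$ for an absolute constant $c>0$ and all large $k$. The best previous lower bound was $k^{\Omega(k)}$. More generally, $\mathrm{HJ}(k,r)\ge r^{2^{ck}}$ for every $r\ge2$. We also obtain doubly exponential lower bounds, at every fixed density below 1, for the density Hales–Jewett theorem and for the multidimensional Szemerédi theorem for corners.

## 1. Introduction

Write $[k]=\{1,\dots,k\}$. A *combinatorial line* in $[k]^N$ is obtained from a word over $[k]\cup\{*\}$ with at least one wildcard $*$, by replacing all wildcards by $j$ for $j=1,\dots,k$. The Hales–Jewett number $\mathrm{HJ}(k,r)$ is the least $N$ such that every $r$-colouring of $[k]^N$ has a monochromatic line. Hales and Jewett [HJ] proved in 1963 that it is finite, and its growth is a basic open problem of Ramsey theory. Shelah [S1] gave a primitive recursive upper bound, and recently did the same for the density version [S2].

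### Previous lower bounds

The strongest lower bounds for large $k$ come from van der Waerden numbers, through $\mathrm{HJ}(k,r)\ge (W(k,r)-1)/(k-1)$.

- Berlekamp [Ber] proved $W(p+1,2)>p2^p$ for primes $p$. Campos, Fox and Schildkraut [CFS] proved $W(k,2)\ge(1-o(1))k2^{k-1}$ for all $k$.
- Fox and Hunter [FH] proved $W(k,3)>2^{k(\log^*k)/4}$ for large $k$. They also proved $W(k,r)\ge r^{(1-\varepsilon)k\log k}$ for $k\ge k_0(\varepsilon)$ and $r\ge(\log k)^{3/\varepsilon}$.
- OpenAI [O] proved $W(k,r)>k^{ck\lfloor\log_2r\rfloor}$ for all large $k$ and all $r\ge2$.

A direct colouring of words gives $\mathrm{HJ}(k,r)\ge r^{k-1}$ [M, Proposition 2]. To our knowledge the record was therefore $\mathrm{HJ}(k,2)\ge k^{\Omega(k)}$, and it was open whether $\mathrm{HJ}(k,2)$ is singly exponential, that is, at most $\exp(k^{O(1)})$. We show that it is not.

### New results

A *corner* of step $d\ne0$ in $\mathbb Z^k$ is a set $\{x,x+de_1,\dots,x+de_k\}$. There are absolute constants $c>0$ and $k_0$ for which the following two theorems hold.

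**Theorem 1.** *For all $k\ge k_0$ and $r\ge2$,*
$$\mathrm{HJ}(k,r)\ge r^{2^{ck}}.$$
*Moreover, $\mathbb Z^k$ has an $r$-colouring with no monochromatic corner of step $0<|d|<r^{2^{ck}}$.*

**Theorem 2.** *Let $1/2\le\delta<1$, $(1-\delta)k\ge k_0$ and $N\le2^{2^{c(1-\delta)k}}$. Then $[k]^N$ has a subset of density at least $\delta$ containing no combinatorial line, and $[N]^k$ has a subset of density at least $\delta$ containing no corner.*

Theorem 2 gives lower bounds for the density theorems of Furstenberg and Katznelson [FK1, FK2]. Some condition on $(1-\delta)k$ is necessary, since every subset of $[k]^N$ of density greater than $1-1/k$ contains a line.

Our results concern growth in $k$. For fixed $k$, with $r\to\infty$ or density tending to zero, the Behrend–Rankin constructions [Beh, R, P] remain stronger. We do not determine the true growth rate of $\mathrm{HJ}(k,2)$, and we obtain no new bound for $W(k,r)$.

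### The method

Our approach resembles the strategy that Csajbók, Mukkamala and Nagy [CMN, Section 5] use for triangle-free sets in Hamming graphs. They first apply a linear statistic, which leaves only triples $x,x+u,x-u$. They then apply a quadratic statistic built so that its second difference on such a triple cannot vanish. This use of second differences goes back to Behrend [Beh].

Our linear statistic turns a combinatorial line into a *cross*, a family of triples $x,x\pm de_t$ with a common centre. We work with Riesz products rather than a quadratic form and use the coordinate directions one after another.

Every step $0<d<2^n$ is detected by one of $n$ frequencies. Suppose that the second differences of our Riesz products nearly vanish on a cross. We show that $d$ is then detected by a set of only $n^{0.995}$ frequencies, determined by the centre of the cross. This compression uses $O(\log n)$ coordinates. Iterating it gives a geometric series, so $O(\log n)$ coordinates suffice in total.

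The Riesz products are well behaved only at typical points. To reach every point we cover by random translates, as is done for caps in [CMN]. Recording the translate would take too many colours, so we choose it by a hat-guessing strategy.

The resulting threshold of $\log n$ coordinates is analogous to the threshold of $\log n$ players in Grolmusz's communication protocol [G]. See [Sh] for the connection between that model and the Hales–Jewett theorem.

### Tools and notation

We use two standard results.

- **Hoeffding's inequality** [H]. Let $Y$ be the average of $L$ independent variables with values in an interval of length $B$. Each of the events $Y-\mathbb EY\ge\eta$ and $Y-\mathbb EY\le-\eta$ has probability at most $\exp(-2L\eta^2/B^2)$.
- **The Lovász local lemma** [AS]. Suppose each of finitely many events has probability at most $p$ and is mutually independent of all but at most $\Delta$ of the others. If $ep(\Delta+1)\le1$, then with positive probability none occurs.

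We write $\log$ for the natural logarithm and $\lg$ for the binary one. Let $\mathbb T=\mathbb R/\mathbb Z$, and let $\|\theta\|$ be the distance from $\theta$ to $0$ in $\mathbb T$. Powers of $\mathbb T$ carry the sup metric and the uniform probability measure.

## 2. Reduction to crosses

The *cross* in $\mathbb Z^h$ with centre $x$ and step $d$ is
$$X(x,d)=\{x\}\cup\{x\pm de_t:1\le t\le h\}.$$
For a finite set of frequencies $\Theta\subset\mathbb T$, put
$$D(\Theta)=\{d\in\mathbb Z:\ \|\theta d\|\ge1/6\text{ for some }\theta\in\Theta\}.$$
A colouring of $\mathbb Z^h$ is **$\Theta$-proper** if no cross with step in $D(\Theta)$ is monochromatic.

For real $n\ge2$, let $h(n)$ be the least positive integer $h$ such that $\mathbb Z^h$ has a $\Theta$-proper 2-colouring for every $\Theta$ with $|\Theta|\le n$. This is a nondecreasing function of $n$.

**Theorem 3.** *There is an absolute constant $C$ such that $h(n)\le C\lg n$ for all $n\ge2$.*

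We first deduce Theorems 1 and 2, with $c=1/(8C)$ and $k_0$ sufficiently large. Put $\Lambda_n=\{2^{-1},\dots,2^{-n}\}$. If $0<|d|<2^n$, then $d$ is an odd multiple of $2^j$ for some $0\le j<n$, and $\|d/2^{j+1}\|=1/2$. Hence
$$0<|d|<2^n\quad\Longrightarrow\quad d\in D(\Lambda_n).\tag{1}$$

Suppose $k\ge2H+1$, and fix a surjection $\varphi:[k]\to\{0,\pm e_1,\dots,\pm e_H\}\subset\mathbb Z^H$. Define
$$\sigma(w)=\sum_{i=1}^N\varphi(w_i)\quad(w\in[k]^N),\qquad \lambda(x)=\sum_{j=1}^kx_j\varphi(j)\quad(x\in\mathbb Z^k).$$
The map $\sigma$ sends a line with $d$ wildcards onto a cross of step $d$. The centre is the sum of $\varphi(w_i)$ over the fixed positions. Likewise, $\lambda$ sends a corner of step $d$ onto a cross of step $d$.

**Proof of Theorem 1.** Let $n=\lfloor2^{(k-1)/(2C)}\rfloor$, $H=h(n)$ and $a=\lfloor\lg r\rfloor$. Then $k\ge2H+1$.

Split $\Lambda_{an}$ into $a$ sets of size $n$, and take a proper 2-colouring of $\mathbb Z^H$ for each. Their product is $\Lambda_{an}$-proper and uses at most $2^a\le r$ colours. Pull it back by $\sigma$ and by $\lambda$. By (1), there is no monochromatic line when $N<2^{an}$, and no monochromatic corner of step $0<|d|<2^{an}$. Finally, $2^{an}\ge r^{n/2}\ge r^{2^{ck}}$. ∎

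**Proof of Theorem 2.** Choose $q=2^a$ with $1/(1-\delta)\le q<2/(1-\delta)$. Let
$$n=\lfloor2^{(1-\delta)k/(4C)}\rfloor,\qquad H=(q-1)h(n).$$
Then $2H+1\le2q\,h(n)\le k$ and $N<2^n$.

Let $\chi:\mathbb Z^{h(n)}\to\mathbb F_2$ be $\Lambda_n$-proper. Write $x\in\mathbb Z^H$ as a tuple of blocks $x^v\in\mathbb Z^{h(n)}$, indexed by $v\in\mathbb F_2^a\setminus\{0\}$. Colour $x$ by the Hamming-code syndrome $\sum_v\chi(x^v)v\in\mathbb F_2^a$.

Let $0<|d|<2^n$. For each $v$, some point of $X(x,d)$ differs from $x$ only in block $v$ and flips $\chi(x^v)$. This adds $v$ to the colour. Thus $X(x,d)$ contains all $q$ colours.

After pulling back, every line in $[k]^N$ and every corner in $[N]^k$ contains all $q$ colours. Deleting a smallest colour class leaves a set of density at least $1-1/q\ge\delta$ with the required property. ∎

The rest of the paper proves Theorem 3.

## 3. Reducing the number of colours

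We will need to pass from $r$ colours to two at a cost subexponential in $r$.

**Lemma 4.** *Let $r\ge2$ and $Q(r)=256^{\lceil\sqrt r\rceil}$. If $\mathbb Z^h$ has a $\Theta$-proper $r$-colouring, then $\mathbb Z^{Q(r)h}$ has a $\Theta$-proper 2-colouring.*

**Proof.** Put $s=\lceil\sqrt r\rceil\ge2$ and $q=16^s$. Let $(a,b)$ be either $(s^2,s)$ or $(s,2)$. We claim that there is a function $f:[a]^q\to[b]$ with the following property:

> For every $u\in[a]^q$ there is a coordinate $j$ such that every change of $u_j$ alone changes $f(u)$.

Choose the values of $f$ independently and uniformly. Given $f(u)$, each coordinate works for $u$ with probability
$$(1-1/b)^{a-1}\ge4^{-a/b}\ge4^{-s},$$
independently of the other coordinates. So the event that no coordinate works for $u$ has probability at most $\exp(-q4^{-s})=\exp(-4^s)$.

This event depends only on the values of $f$ within Hamming distance 1 of $u$. It is therefore mutually independent of the events at distance more than 2. At most $(qa)^2\le256^ss^4$ points, including $u$, lie within distance 2 of $u$. Since $e\cdot256^ss^4\exp(-4^s)\le1$ for $s\ge2$, the local lemma proves the claim.

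Given a $\Theta$-proper $a$-colouring $\chi$ of $\mathbb Z^h$, colour $x=(x^1,\dots,x^q)\in\mathbb Z^{qh}$ by $f(\chi(x^1),\dots,\chi(x^q))$. Let $j$ be a coordinate that works for this argument of $f$. If $d\in D(\Theta)$, some $y\in X(x^j,d)$ has $\chi(y)\ne\chi(x^j)$. Replacing $x^j$ by $y$ gives a point of $X(x,d)$ with a different colour from $x$. So the new $b$-colouring is $\Theta$-proper.

Apply this twice, going from $s^2\ge r$ colours to $s$ and then to 2. The dimension is multiplied by $q^2=Q(r)$. ∎

In particular, $h(n)$ is finite. Divide $\mathbb T$ into six equal half-open arcs, and colour $x\in\mathbb Z$ by the list of arcs containing $\theta x$ for $\theta\in\Theta$. This colouring is $\Theta$-proper, so $h(n)\le Q(6^{\lfloor n\rfloor})$.

## 4. Compressing a set of frequencies

Fix $\gamma=199/200$.

**Proposition 5.** *For every integer $m\ge2$ there is $n_0(m)$ with the following property. Let $n\ge n_0(m)$ be real, let $|\Theta|\le n$, and put $\ell=\lfloor(\lg n)/20\rfloor$. There are sets $W_1,\dots,W_m\subseteq\mathbb Z^{m\ell}$, and a set $\Theta_x\subset\mathbb T$ for each $x\in\mathbb Z^{m\ell}$, such that:*

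*(i) every $x$ lies in all but at most one of $W_1,\dots,W_m$;*

*(ii) $|\Theta_x|\le n^\gamma$ for every $x$;*

*(iii) if $d\in D(\Theta)$ and $X(x,d)\subseteq W_g$ for some $g$, then $d\in D(\Theta_x)$.*

Throughout this section $n$ is sufficiently large in terms of $m$, and
$$L=\lceil n(\log n)^2\rceil,\qquad\varepsilon=n^{-1/20},\qquad b=\lceil\sqrt n\rceil,\qquad M=\lceil\exp(n^{3/5})\rceil.$$
Note that $2^\ell\le n^{1/20}$ and $\ell\varepsilon=o(1)$.

### 4.1. From one detecting frequency to many

The first lemma is a version of the usual random construction of small-bias sets (compare [NN]).

**Lemma 6.** *There are $\alpha_1,\dots,\alpha_L\in\mathbb T$, not necessarily distinct, such that*
$$\frac1L\sum_{i=1}^L\cos(2\pi\alpha_id)\le\frac14\qquad\text{for all }d\in D(\Theta).$$

**Proof.** We may assume $\Theta=\{\theta_1,\dots,\theta_p\}$ with $1\le p\le n$. Let $U=\{u\in\mathbb T^p:\max_j\|u_j\|\ge1/6\}$. Choose $v_1,\dots,v_L$ independently and uniformly from $\{0,\dots,19\}^p$. If $\|u_j\|\ge1/6$, then
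$$\left|\mathbb E\,e^{2\pi\mathrm i\,v_1\cdot u}\right|\le\left|\frac1{20}\sum_{a=0}^{19}e^{2\pi\mathrm i\,au_j}\right|\le\frac1{20|\sin\pi u_j|}\le\frac1{10}.$$
Put $G(u)=L^{-1}\sum_i\cos(2\pi v_i\cdot u)$. For each fixed $u\in U$, Hoeffding's inequality gives $\Pr(G(u)>1/5)\le e^{-L/200}$.

Partition $\mathbb T^p$ into $\lceil n^2\rceil^p$ cubes of side at most $n^{-2}$. Fix a point of $U$ in each cube that meets $U$. Since $\lceil n^2\rceil^ne^{-L/200}<1$, we can choose the $v_i$ so that $G\le1/5$ at all these points. On each cube $G$ varies by at most $2\pi\cdot19\,p\,n^{-2}\le1/20$. Hence $G\le1/4$ on all of $U$.

Now take $\alpha_i=\sum_jv_{ij}\theta_j$, and evaluate $G$ at $u=(\theta_1d,\dots,\theta_pd)$. ∎

### 4.2. Second differences of Riesz products

For $u\in\mathbb T^\ell$ and $0\le t\le\ell$, define
$$R_t(u)=\prod_{j=1}^t(1+\cos2\pi u_j),\qquad S(u)=\sqrt{R_\ell(u)}=\prod_{j=1}^\ell\sqrt2\,|\cos\pi u_j|,$$
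so that $R_0=1$. Since $2\sqrt2/\pi<0.901<2^{-1/7}$, we have
$$\int R_t=1,\qquad\int S=(2\sqrt2/\pi)^\ell\le2n^{-1/140}.$$
Let $\mathcal F=\{R_1,\dots,R_\ell,S\}$. Each $F\in\mathcal F$ takes values in $[0,2^\ell]$ and has Lipschitz constant at most $2\pi\ell2^\ell$.

An *array* is an element $z=(z_1,\dots,z_L)$ of $(\mathbb T^\ell)^L$. Call it *$\eta$-typical* if
$$\left|\frac1L\sum_{i=1}^LF(z_i)-\int F\right|\le\eta\qquad\text{for every }F\in\mathcal F.$$
*Typical* means $\varepsilon$-typical. Define
$$I(z)=\{i\in[L]:R_\ell(z_i)\ge1/25\}.$$
Every $i\in I(z)$ has $S(z_i)\ge1/5$. So a typical array satisfies
$$|I(z)|\le5\sum_iS(z_i)\le5L(2n^{-1/140}+\varepsilon)\le n^\gamma/m.\tag{2}$$

The next lemma is the main step. It shows that this small set of indices still contains a detecting frequency.

**Lemma 7.** *Let $\beta_1,\dots,\beta_L\in\mathbb T$ satisfy $L^{-1}\sum_i\cos2\pi\beta_i\le1/4$. Suppose that $z$ and all $2\ell$ arrays*
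$$(z_i+\beta_ie_t)_{i\in[L]},\qquad(z_i-\beta_ie_t)_{i\in[L]}\qquad(1\le t\le\ell)$$
*are typical. Then $\|\beta_i\|\ge1/6$ for some $i\in I(z)$.*

**Proof.** We have $R_t(u)-R_{t-1}(u)=R_{t-1}(u)\cos2\pi u_t$, and $R_{t-1}$ does not depend on $u_t$. The addition formula for the cosine therefore gives
$$R_t(u)-\frac{R_t(u+\beta e_t)+R_t(u-\beta e_t)}2=(1-\cos2\pi\beta)\bigl(R_t(u)-R_{t-1}(u)\bigr).\tag{3}$$
Put
$$\psi_t=\frac1L\sum_{i=1}^L(1-\cos2\pi\beta_i)R_t(z_i).$$
Average (3) over the pairs $(u,\beta)=(z_i,\beta_i)$. The right side becomes $\psi_t-\psi_{t-1}$. On the left, each of the three averages of $R_t$ is within $\varepsilon$ of 1, by typicality. Hence $|\psi_t-\psi_{t-1}|\le2\varepsilon$. Since $\psi_0\ge3/4$, we get
$$\psi_\ell\ge3/4-2\ell\varepsilon=0.75-o(1).$$

Suppose that $\|\beta_i\|<1/6$ for every $i\in I(z)$. Then $1-\cos2\pi\beta_i<1/2$ for these indices. For every other index, $(1-\cos2\pi\beta_i)R_\ell(z_i)\le2/25$. Therefore
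$$\psi_\ell\le\frac{1+\varepsilon}2+\frac2{25}=0.58+o(1),$$
a contradiction. ∎

### 4.3. Translates and a tournament

**Lemma 8.** *There are arrays $s_1,\dots,s_M$ such that, for every array $z$, fewer than $b$ indices $a\in[M]$ have $z+s_a$ not typical.*

**Proof.** Choose the $s_a$ independently and uniformly. For fixed $z$, the $L$ entries of $z+s_a$ are independent and uniform in $\mathbb T^\ell$. By Hoeffding's inequality, $z+s_a$ fails to be $(\varepsilon/2)$-typical with probability at most
$$2(\ell+1)\exp\left(-\frac{L\varepsilon^2}{2\cdot4^\ell}\right)\le\exp(-n^{4/5}).$$
These events are independent for different $a$. So the probability that at least $b$ of them occur is at most
$$\bigl(M\exp(-n^{4/5})\bigr)^b\le\exp(-n^{13/10}/2).$$

Consider the grid of arrays whose $L\ell$ coordinates are all multiples of $1/\lceil n\rceil$. It has $\lceil n\rceil^{L\ell}=\exp(n^{1+o(1)})$ points. By the union bound, we can fix the $s_a$ so that every grid point has fewer than $b$ translates that are not $(\varepsilon/2)$-typical.

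Every array $z$ is within $1/n$ of a grid point $z'$. Since $2\pi\ell2^\ell/n\le\varepsilon/2$, the array $z+s_a$ is typical whenever $z'+s_a$ is $(\varepsilon/2)$-typical. ∎

**Lemma 9** (Erdős [E]). *There is a tournament on $[M]$ in which, for every set $B$ of at most $mb$ vertices, some vertex beats all vertices of $B$.*

**Proof.** It suffices to treat sets of size exactly $u=mb$. In a uniformly random tournament, the probability that some such set has no vertex beating all of it is at most
$$M^u(1-2^{-u})^{M-u}\le\exp\bigl(u\log M-(M-u)2^{-u}\bigr).$$
This is less than 1, because $u=O_m(\sqrt n)$ and $\log M\sim n^{3/5}$. ∎

### 4.4. Proof of Proposition 5

We use $m$ blocks of coordinates, and choose the translate for each block by looking only at the *other* blocks. The tournament ensures that at most one choice is bad. This is a finite analogue of the Sierpiński–Freiling symmetry argument [F].

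Fix the objects given by Lemmas 6, 8 and 9. For $y\in\mathbb Z^\ell$, put
$$z(y)=(\alpha_1y,\dots,\alpha_Ly),\qquad B(y)=\{a\in[M]:z(y)+s_a\text{ is not typical}\}.$$
Then $|B(y)|<b$.

Write $x\in\mathbb Z^{m\ell}$ as $(x^1,\dots,x^m)$ with $x^g\in\mathbb Z^\ell$. Let $a_g(x)$ be the least vertex that beats every vertex of $\bigcup_{j\ne g}B(x^j)$. It exists by Lemma 9, and **it does not depend on $x^g$**. Define
$$W_g=\{x:a_g(x)\notin B(x^g)\},$$
$$\Theta_x=\bigcup_{g:\ x\in W_g}\bigl\{\alpha_i:\ i\in I\bigl(z(x^g)+s_{a_g(x)}\bigr)\bigr\}.$$

*(i)* Suppose $x\notin W_g$ and $x\notin W_j$, where $g\ne j$. Since $a_g(x)\in B(x^g)$, the vertex $a_j(x)$ beats $a_g(x)$. By symmetry, $a_g(x)$ beats $a_j(x)$. This is impossible in a tournament.

*(ii)* Every array in the definition of $\Theta_x$ is typical, so (2) gives $|\Theta_x|\le n^\gamma$.

*(iii)* Let $d\in D(\Theta)$ and $X(x,d)\subseteq W_g$. Put $a=a_g(x)$. Replacing $x^g$ by $x^g\pm de_t$ leaves $a_g$ unchanged and gives a point of $W_g$. Hence $z=z(x^g)+s_a$ is typical, and so are all the arrays
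$$z(x^g\pm de_t)+s_a=(z_i\pm\alpha_id\,e_t)_{i\in[L]}\qquad(1\le t\le\ell).$$
By Lemma 6, we may apply Lemma 7 with $\beta_i=\alpha_id$. It gives $i\in I(z)$ with $\|\alpha_id\|\ge1/6$. Since $x\in W_g$, we have $\alpha_i\in\Theta_x$. Thus $d\in D(\Theta_x)$. ∎

## 5. Proof of Theorem 3

Compressing $K$ times multiplies $\lg n$ by $\gamma^K$. By Proposition 5(i), it will multiply the number of colours by only $K+1$, and Lemma 4 removes the extra colours at a cost subexponential in $K$.

Since $Q(2K+2)=\exp(O(\sqrt K))$, we can fix an absolute integer $K\ge1$ with
$$Q(2K+2)\,\gamma^K\le1/2.\tag{4}$$
Put $m=K+1$ and $Q=Q(2m)$. Take $n_0=n_0(m)\ge2$ from Proposition 5, and let $n_*=n_0^{\gamma^{-K}}$. We claim that
$$h(n)\le Q\left(Km\lg n+h\bigl(n^{\gamma^K}\bigr)\right)\qquad(n\ge n_*).\tag{5}$$

Let $n\ge n_*$ and $|\Theta|\le n$. For $0\le j\le K$, put $N_j=n^{\gamma^j}\ge n_0$. For $1\le j\le K$, put $\ell_j=\lfloor(\lg N_{j-1})/20\rfloor$. Fix the following choices once and for all.

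- For each $j\in[K]$ and each $\Gamma\subset\mathbb T$ with $|\Gamma|\le N_{j-1}$, apply Proposition 5 to $\Gamma$ with parameter $N_{j-1}$. Call the resulting sets $W_g^{j,\Gamma}\subseteq\mathbb Z^{m\ell_j}$. Write $T_j(\Gamma,u)$ for the frequency set assigned to $u\in\mathbb Z^{m\ell_j}$. It has size at most $N_j$.
- For each $\Gamma$ with $|\Gamma|\le N_K$, fix a $\Gamma$-proper 2-colouring $\chi_\Gamma$ of $\mathbb Z^{h(N_K)}$.

**The colouring.** Consider a point
$$x=(u_1,\dots,u_K,y)\in\mathbb Z^{m\ell_1}\times\dots\times\mathbb Z^{m\ell_K}\times\mathbb Z^{h(N_K)}.$$
Define $\Gamma_0=\Theta$ and $\Gamma_j=T_j(\Gamma_{j-1},u_j)$. Then $|\Gamma_j|\le N_j$, and $\Gamma_j$ depends only on $u_1,\dots,u_j$.

For each $j$, the condition $u_j\in W_g^{j,\Gamma_{j-1}}$ fails for at most one $g\in[m]$. Since $m>K$, some $g$ satisfies all $K$ conditions. Let $g(x)$ be the least such $g$, and give $x$ the colour
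$$\bigl(g(x),\ \chi_{\Gamma_K}(y)\bigr).$$
This uses at most $2m$ colours.

**The colouring is $\Theta$-proper.** Suppose that $d\in D(\Theta)$ and that $X(x,d)$ is monochromatic. Let $g=g(x)$, and let $\Gamma_0,\dots,\Gamma_K$ be the sets associated with the centre $x$. We show by induction that $d\in D(\Gamma_j)$ for all $j$. This holds for $j=0$.

Suppose $d\in D(\Gamma_{j-1})$. Replace the block $u_j$ of $x$ by any $u\in X(u_j,d)$. The resulting point lies in $X(x,d)$, so the first component of its colour is $g$. Its first $j-1$ blocks are unchanged, so it has the same set $\Gamma_{j-1}$. Hence $u\in W_g^{j,\Gamma_{j-1}}$. This proves
$$X(u_j,d)\subseteq W_g^{j,\Gamma_{j-1}},$$
and Proposition 5(iii) gives $d\in D(\Gamma_j)$.

Thus $d\in D(\Gamma_K)$. Changing $y$ does not change $\Gamma_K$, so $X(y,d)$ is monochromatic under $\chi_{\Gamma_K}$. This contradicts the choice of $\chi_{\Gamma_K}$.

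We have constructed a $\Theta$-proper $2m$-colouring in dimension at most $Km\lg n+h(N_K)$. Lemma 4 now gives (5).

**Solving the recursion.** Let $C=\max\{h(n_*),\,2QKm\}$, which is finite by Section 3. For $2\le n\le n_*$, monotonicity gives $h(n)\le C\le C\lg n$.

For $n>n_*$, induct on the number of applications of $n\mapsto n^{\gamma^K}$ needed to reach $[2,n_*]$. By (4) and (5),
$$h(n)\le QKm\lg n+Q\gamma^KC\lg n\le\frac C2\lg n+\frac C2\lg n=C\lg n.$$
This proves Theorem 3, and with it Theorems 1 and 2. ∎
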